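\documentclass[reqno, 11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{notat}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ma}{\mathbf}
\newcommand{\mcal}{\mathcal}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathfrak{D}}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ve}{\varepsilon}
\newcommand{\lap}{\lessapprox}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\meas}{meas}

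\begin{document}

\title[Four linear forms as sums of two squares]{The error term for four
binary linear forms as sums of two squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sum of $r(L_1(\x))\cdots r(L_4(\x))$ over integer vectors $\x$
of size $X$, for arbitrary pairwise non-proportional binary linear forms
$L_1,\ldots,L_4$. We obtain the expected asymptotic formula with error
$O(X^{15/8+\ve})$ for convex regions, and with error $O(X^{7/4+\ve})$ for
smooth weights. The first estimate replaces a logarithmic saving due to de la
Bret\`eche and Browning. The second raises the saving in the exponent obtained
by Browning and Munshi from $1/320$ to $1/4$.
\end{abstract}

\maketitle

\section{Introduction}

Let $r(n)$ be the number of representations of $n\in\Z$ as a sum of two
squares. Given linear forms $L_1,\ldots,L_4\in\Z[x_1,x_2]$ and a region
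$\RR\subset\R^2$, we ask how accurately one can evaluate
$$
S(X):=\sum_{\x\in\Z^2\cap X\RR}r(L_1(\x))r(L_2(\x))r(L_3(\x))r(L_4(\x)).
$$
Equivalently, one is counting integer points on an intersection of two quadrics
in eight variables, which lies exactly at the square-root barrier for the circle
method. Sums of this kind underlie the proof of Manin's conjecture for split
Ch\^atelet surfaces \cite{BBP}. We say that $L_1,\ldots,L_4,\RR$ satisfy
\textsf{NH} if
\begin{enumerate}
\item[(i)] $\RR$ is open, bounded and convex,
\item[(ii)] the forms $L_1,\ldots,L_4$ are pairwise linearly independent,
\item[(iii)] each $L_i$ is positive on $\RR$.
\end{enumerate}
Condition (ii) is in force throughout the paper. As in \cite{BB}, let
$L_\infty$ be the largest modulus of a coefficient of the $L_i$, and put
$$
r_\infty:=\sup_{\x\in\RR}\max\{|x_1|,|x_2|\},\qquad
r':=\sup_{\x\in\RR}\max_i|L_i(\x)|.
$$

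The first asymptotic formula is due to Heath-Brown \cite{HB03}, who took $x_1$
odd and assumed that $L_i(\x)\equiv x_1\bmod 4$. De la Bret\`eche and Browning
\cite{BB} relaxed this normalisation and sharpened the error term to
\begin{equation}\label{eq:BB}
O\Big(\frac{L_\infty^\ve r_\infty r'X^2}{(\log X)^{\eta-\ve}}\Big),\qquad
\eta=0.08607\ldots,
\end{equation}
for $r'X^{1-\ve}\geq1$. Matthiesen \cite{M} treated any number of forms,
without an explicit error term. A power saving was first achieved by Browning
and Munshi \cite{BM2}, who obtained the error $O(X^{2-1/320+\ve})$ for a
smoothly weighted version of Heath-Brown's sum. More recently, Leung and Pandey
\cite{LP} obtained $O(X^{2-1/236+\ve})$ in the balanced range of an allied
smoothed problem in eight variables, attached to the divisor function of
$x_1^4+x_2^4$.

To state our results, let $\chi$ be the non-principal character modulo $4$. For
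non-zero $u\in\Z_p$ put
$$
r_p(u):=\Big(1-\frac{\chi(p)}{p}\Big)\sum_{0\leq a\leq\nu_p(u)}\chi(p)^a
\qquad(p>2).
$$
Let $r_2(u)$ be $2$ if $2^{-\nu_2(u)}u\equiv1\bmod4$, and $0$ otherwise. Set
$$
\sigma_p:=\int_{\Z_p^2}\prod_{i=1}^4r_p(L_i(\x))\,\d\x,\qquad
\Sing:=\prod_p\sigma_p.
$$
The product converges absolutely, and for odd $p$ the factor $\sigma_p$ is the
one denoted by $\sigma_p^*$ in \cite{BB}.

\begin{thm}\label{t:sharp}
There is an absolute constant $\kappa$ with the following property. Assume that
$L_1,\ldots,L_4,\RR$ satisfy \textsf{NH} and that $r_\infty X\geq1$. Then for
any $\ve>0$ we have
$$
S(X)=\pi^4\Sing\meas(\RR)X^2+O\big(L_\infty^\kappa(r_\infty X)^{15/8+\ve}\big).
$$
\end{thm}

No $2$-adic hypothesis is needed. The proof also gives an asymptotic formula
for small regions, such as a square of side $X^{9/10+\ve}$ at distance $O(X)$
from the origin; see \eqref{eq:convex}. With a smooth weight the saving is
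twice as large. Let $\mcal C$ be the cone in $\R^2$ on which all the $L_i$ are
positive, and write
$$
S(w):=\sum_{\x\in\Z^2}w(\x)\prod_{i=1}^4r(L_i(\x)).
$$

\begin{thm}\label{t:smooth}
Let $\omega:\R^2\to\R$ be smooth and compactly supported, and put
$w(\x)=\omega(\x/X)$ for $X\geq1$. Then
$$
S(w)=\pi^4\Sing X^2\int_{\mcal C}\omega(\x)\,\d\x
+O_{\omega,L_1,\ldots,L_4}\big(X^{7/4+\ve}\big).
$$
\end{thm}

The class of weights includes those of \cite{BM2}, and the parity condition
imposed there can be inserted as in \S\ref{s:lattice}.

Our next result concerns the more general sums of \cite{BB}. Let
$\ma d,\ma D\in\N^4$ with $d_i\mid D_i$, and let
$\Gamma_{\ma D}=\{\x\in\Z^2:D_i\mid L_i(\x)\}$. For $j\in\{*,0,1\}$ put
$$
S_j(X;\ma d,\Gamma_{\ma D}):=
\sum_{\substack{\x\in\Gamma_{\ma D}\cap X\RR\\ 2\nmid x_1,\ x_2\equiv j\bmod2}}
\ \prod_{i=1}^4r\Big(\frac{L_i(\x)}{d_i}\Big),
$$
where $x_2$ is unrestricted if $j=*$.

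\begin{thm}\label{t:lattice}
There are absolute constants $\kappa,\delta>0$ with the following property.
Assume \textsf{NH}, let $r'X\geq1$, and put $\mcal L=D_1D_2D_3D_4L_\infty$.
Then there is a number $c_j$, independent of $X$ and $\RR$, such that
$$
S_j(X;\ma d,\Gamma_{\ma D})=c_j\meas(\RR)X^2
+O\Big(\min\Big\{\mcal L^\kappa(1+r_\infty X)^{15/8+\ve},\
\frac{\mcal L^\ve r_\infty r'X^2}{(r'X)^\delta}\Big\}\Big).
$$
\end{thm}

The second term in the minimum retains all the uniformity of \eqref{eq:BB}.
Thus the error terms in \cite[Theorems 1--3]{BB} are improved for every choice
of the parameters. All of these results will be deduced from the following
estimate, in which $\|w\|_2$ is the norm in $L^2(\R^2)$.

\begin{thm}\label{t:main}
There is an absolute constant $\kappa$ with the following property. Let
$1\leq T\leq X^{1/6}$ and $Y=X/T$. Let $w:\R^2\to\R$ be smooth and supported in
$$
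\{\x\in[-X,X]^2:L_3(\x)\geq Y,\ L_4(\x)\geq Y\}.
$$
Suppose that its partial derivatives of order $k$ are $O_k(Y^{-k})$, for all
$k\geq0$. Then
$$
S(w)=\pi^4\Sing\int_{\mcal C}w(\x)\,\d\x
+O\Big(L_\infty^\kappa X^\ve\big(X^{3/4}T^{3/2}\|w\|_2+1\big)\Big).
$$
\end{thm}

The starting point of the proof is due to Browning and Munshi \cite{BM1,BM2}.
One opens $r(L_4)$ and uses the resulting modulus $d$ to lower the conductor of
the $\delta$-method. After Poisson summation a Jacobi symbol $(\Delta(\m)/d)$
appears, where $\Delta$ is a quartic form in the dual vector $\m\in\Z^6$. In
\cite{BM2} the sum over $d$ is estimated for each $\m$ separately, and there is
a further loss at the primes of bad reduction. We bound the exponential sums at
all primes by one argument, and we obtain square-root cancellation in $d$ on
average over $\m$. The weights attached to $d$ oscillate with $\m$. To deal
with this we divide the dual space into cells on which the weights are
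essentially constant, and we count how often $\Delta$ takes the same value twice
in one cell. This count is responsible for the exponent $3/2$ of $T$.

We do not claim that the exponents $15/8$ and $7/4$ are best possible. The
former cannot be replaced by a number less than $1$: for $\RR=(1,2)^2$ the sum
$S(X)$ is constant between consecutive multiples of $1/2$. To go below $7/4$ by
the present route one would need cancellation between different $\m$, and we
have not been able to establish this.

\begin{notat}
We write $\e(x)=\exp(2\pi ix)$, and $d\sim D$ means $D\leq d<2D$. The symbols
$\ve$ and $\kappa$ stand for an arbitrarily small positive number and for an
absolute constant, neither necessarily the same at each occurrence. Implied
constants may depend on $\ve$ and on the constants in the derivative bounds for
$w$. For $z=(z',z'')$ we put $\Nm(z)=z'^2+z''^2$. Vectors with six coordinates
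are written as triples of pairs, such as $\z=(z_1,z_2,z_3)$, and
$\Nm(\z)=(\Nm(z_1),\Nm(z_2),\Nm(z_3))$.
\end{notat}

\section{The exponential sums}\label{s:exp}

Write $L_i=a_ix_1+b_ix_2$ and $\Delta_{ij}=a_ib_j-a_jb_i$, and put
$\DD=6\prod_{i<j}|\Delta_{ij}|$. After interchanging $L_1$ and $L_2$ if
necessary, we have $M:=\Delta_{12}>0$. To a vector $\bu=(u_1,u_2,u_3)$ we
attach coordinates $\x=(x_1,x_2)$ and $x_3$ by
\begin{equation}\label{eq:coord}
u_1=L_1(\x),\qquad u_2=L_2(\x),\qquad u_3=L_3(\x)+x_3.
\end{equation}
Let $\Lambda\subseteq\Z^3$ be the lattice of $\bu$ for which $x_1,x_2,x_3$ are
integers. It contains $M\Z^3$. We have
$$
M\big(sx_3+tL_4(\x)\big)=\ell_1(s,t)u_1+\ell_2(s,t)u_2+\ell_3(s,t)u_3,
$$
where
$$
\ell_1=\Delta_{23}s-\Delta_{24}t,\qquad
\ell_2=-\Delta_{13}s+\Delta_{14}t,\qquad \ell_3=\Delta_{12}s.
$$
The coefficient of $s$ in each $\ell_i$ divides $\DD$. So do the three
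resultants of the $\ell_i$, which up to sign are $\Delta_{12}\Delta_{34}$,
$\Delta_{12}\Delta_{24}$ and $\Delta_{12}\Delta_{14}$. Put
$P=\ell_1\ell_2\ell_3$. For $\m\in\Z^6$ and $\n=\Nm(\m)$, define
$$
G(s,t):=n_1\ell_2\ell_3+n_2\ell_1\ell_3+n_3\ell_1\ell_2=As^2+Bst+Ct^2,
\qquad \Delta:=B^2-4AC.
$$
We regard $A$ and $\Delta$ as functions of $\m$ or of $\n$. The value of $G$ at
a zero of $\ell_i$ is a non-zero multiple of $n_i$ if $n_i\neq0$, and vanishes
otherwise. In particular $G$ determines $\n$.

For $\gcd(b,d)=1$ the classical evaluation of Gauss sums gives
\begin{equation}\label{eq:gamma}
\gamma(b/d):=\frac1{d^2}\sum_{z\bmod d}\e\Big(\frac{-b\Nm(z)}{d}\Big)=
\begin{cases}
\chi(d)/d,&\text{if $2\nmid d$},\\
0,&\text{if $d\equiv2\bmod4$},\\
-2i\chi(b)/d,&\text{if $4\mid d$}.
\end{cases}
\end{equation}
The sums that we shall meet are
\begin{equation}\label{eq:Sdq}
S(d,q;\m):=\sum_{\substack{a\bmod dq\\ \gcd(a,q)=1}}
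\sum_{\substack{b\bmod d\\ \gcd(b,d)=1}}\frac{\gamma(b/d)}{(Mdq)^6}
\sum_{\substack{\z\bmod Mdq\\ \Nm(\z)\in\Lambda}}
\e\Big(\frac{ax_3}{dq}+\frac{bL_4(\x)}{d}+\frac{\m\cdot\z}{Mdq}\Big),
\end{equation}
where $\x,x_3$ are attached to $\bu=\Nm(\z)$.

Fix a prime $p$ and put $j=\nu_p(d)$, $k=\nu_p(q)$ and $e=\nu_p(\DD)$. Let
$\psi$ be the standard additive character of $\Q_p$, with kernel $\Z_p$. Define
$\Lambda_p=\Lambda\otimes\Z_p$,
$\gamma_p(\beta)=\int_{\Z_p^2}\psi(-\beta\Nm(z))\,\d z$, and
$$
\mcal G(a,b):=\gamma_p(b/d)\int_{\substack{\z\in\Z_p^6\\ \Nm(\z)\in\Lambda_p}}
\psi\Big(\sum_{i=1}^3\big(\alpha_i\Nm(z_i)+\xi_i\cdot z_i\big)\Big)\d\z,
$$
with $\alpha_i=\ell_i(a,bq)/(Mdq)$ and $\xi_i=m_i/(Mdq)$. Let $\Omega$ be the
set of $(a,b)\in\Z_p^2$ such that $p\nmid a$ if $k\geq1$, and $p\nmid b$ if
$j\geq1$. By the Chinese remainder theorem,
\begin{equation}\label{eq:euler}
S(d,q;\m)=d^2q\prod_pI_p,\qquad I_p:=\int_\Omega\mcal G(a,b)\,\d a\,\d b.
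\end{equation}
Plainly $|I_p|\leq1$, and $I_p=1$ if $p\nmid\DD dq$.

\begin{lem}\label{l:local}
\textup{(i)} The integral $I_p$ depends on $d$ only through $j$. If
$\m=\ma0$, it depends on $q$ only through $k$.

\textup{(ii)} If $j=1$ and $p\nmid\DD qAn_1n_2n_3$, then
$p^5I_p=\big(\frac{\Delta}{p}\big)+\frac3p$.

\textup{(iii)} In all cases we have
$$
I_p\ll p^{\kappa e}(j+1)p^{-5j-4k}\gcd(p^k,A)\gcd(p^{2j},\Delta)^{1/2}.
$$
\end{lem}

Estimates of the same nature, for primes of good reduction, appear in
\cite{BM2}.

\begin{proof}
Let $v\in\Z_p^\times$. Replacing $d$ by $vd$ is undone by the substitutions
$\z\mapsto v\z$ and $(a,b)\mapsto(a/v,b/v)$, since
$\gamma_p(\beta/v^2)=\gamma_p(\beta)$. When $\m=\ma0$, replacing $q$ by $vq$ is
undone by $a\mapsto va$. This proves (i).

In (ii) we have $p\nmid m_i$, so that $\mcal G(a,b)=0$ when $p\mid P(a,bq)$.
Otherwise completing the square gives
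$$
\mcal G(a,b)=\frac{\chi(p)^4}{p^4}\,\psi\Big(\frac{-G(a,bq)}{4Mdq\,P(a,bq)}\Big).
$$
Put $a=sbq$ and sum over $b$ modulo $p$. We find that $p^6I_p$ is the sum of
the Ramanujan sums $c_p(G(s,1))$ over the $p-3$ residues $s$ with
$p\nmid P(s,1)$. The polynomial $G(s,1)$ has $1+(\frac\Delta p)$ roots modulo
$p$, and none of them is a root of $P(s,1)$. Hence
$p^6I_p=p(1+(\frac\Delta p))-(p-3)$, as required.

For (iii) we may suppose that $j+k\geq1$. Then both $(a,b)$ and $(a,bq)$ are
primitive for $(a,b)\in\Omega$. In the rest of this proof $|\cdot|_p$ is the
$p$-adic maximum norm, and $F_1\preceq F_2$ means $F_1\ll p^{\kappa e}F_2$.

\smallskip
\emph{Gauss integrals.}
For a coset $\mcal B\subseteq\Z_p^2$ of $p^e\Z_p^2$, and for $\alpha\neq0$ and
$\xi\in\Q_p^2$, let
$$
g(\alpha)=\int_{\mcal B}\psi(\alpha\Nm(z)+\xi\cdot z)\,\d z.
$$
Squaring out gives $|g(\alpha)|\leq|2\alpha|_p^{-1}$. On translating $z$ by
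vectors $y\in p^e\Z_p^2$ with $|\alpha y|_p\leq1$, we see that $g(\alpha)=0$
unless $|\xi|_p\leq\max\{|\alpha|_p,p^e\}$. Let $\Theta$ be the group of units
$\theta\equiv1\bmod p^{12e}$. We claim that
\begin{equation}\label{eq:scale}
g(\theta\alpha)=\psi\Big((1-\theta^{-1})\frac{\Nm(\xi)}{4\alpha}\Big)g(\alpha)
\qquad(\theta\in\Theta,\ |\alpha|_p\geq p^{-3e}).
\end{equation}
Put $\zeta=\xi/(2\alpha)$. Both sides vanish unless $|\zeta|_p\leq p^{5e}$, so
we assume this. Identify $\Z_p^2$ with the ring $\Z_p[\iota]$, where
$\iota^2=-1$. Then $\theta=\Nm(v)$ for a unit $v\equiv1\bmod p^{6e}$ of this
ring. Indeed, the norm is surjective on units if $e=0$, and we may take
$v=\sqrt\theta$ if $e\geq1$. Completing the square and substituting
$y=v(z+\zeta/\theta)$, we get
$$
g(\theta\alpha)=\psi\Big(\frac{-\Nm(\xi)}{4\theta\alpha}\Big)
\int_{v\mcal B+v\zeta/\theta}\psi(\alpha\Nm(y))\,\d y.
$$
The domain of integration is $\mcal B+\zeta$ for every $\theta$, and
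\eqref{eq:scale} follows.

\smallskip
\emph{Averaging over dilations.}
Let $\mcal G^*(a,b)$ be the mean of $\mcal G(\theta a,\theta b)$ over
$\theta\in\Theta$. Then $I_p=\int_\Omega\mcal G^*$. Call $(a,b)\in\Omega$
regular if $\nu_p(\ell_i(a,bq))\leq j+k+3e$ for each $i$, and let $\Omega'$ be
the set of regular points. The function $\mcal G^*$ depends on $a$ only modulo
$p^{j+k}$. For fixed $b$, the irregular $a$ form a proportion at most
$3p^{-2e-1}\leq3/5$ of any such residue class. Hence
$$
I_p\ll\int_{\Omega'}|\mcal G^*(a,b)|\,\d a\,\d b.
$$
On $\Omega'$ we have $|\alpha_i|_p\geq p^{-3e}$. The condition
$\Nm(\z)\in\Lambda_p$ depends only on $\z$ modulo $p^e$, so that the integral
defining $\mcal G$ is a sum of at most $p^{6e}$ products of three integrals of
the type $g$. Moreover $\gamma_p(b/d)\preceq p^{-j}$, and
$\gamma_p(\theta b/d)=\gamma_p(b/d)$ since $\theta$ is the norm of a unit.
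Writing $G,P$ for their values at $(a,bq)$, we obtain
$$
\mcal G(a,b)\preceq p^{-4j-3k}|P|_p^{-1},\qquad
\mcal G(\theta a,\theta b)=\psi\big((1-\theta^{-1})\Upsilon\big)\mcal G(a,b),
$$
with $\Upsilon=G/(4MdqP)$. The mean of $\psi(-\Upsilon/\theta)$ over $\Theta$
is $\preceq\min\{1,|\Upsilon|_p^{-1}\}$. Thus
\begin{equation}\label{eq:Gstar}
\mcal G^*(a,b)\preceq p^{-5j-4k}\min\big\{p^{j+k}|P|_p^{-1},\ |G|_p^{-1}\big\}
\qquad((a,b)\in\Omega').
\end{equation}

\smallskip
\emph{Integration.}
At most one of the $\ell_i(a,bq)$ has valuation exceeding $e$. If $k>e$ then
none does, since $a$ is a unit. If $k\leq e$ then all the valuations are at
most $j+4e$ on $\Omega'$. Furthermore $p^h\mid\ell_i(a,bq)$ on a set of measure
at most $p^{e-h}$. It follows that $|P|_p^{-1}\preceq p^j$ on $\Omega'$, and
that $\int_{\Omega'}|P|_p^{-1}\preceq j+1$.

If $p^k\nmid A$ then $|G|_p^{-1}=\gcd(p^k,A)$, and (iii) is immediate from
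\eqref{eq:Gstar}. Suppose that $p^k\mid A$. The first term in the minimum gives
\begin{equation}\label{eq:first}
I_p\preceq(j+1)p^{-5j-4k}p^{k+j}.
\end{equation}
This suffices if $\Delta=0$. Otherwise write $G(a,bq)=qG_1(a,b)$, where
$G_1=(A/q)a^2+Bab+Cqb^2$ has coefficients in $\Z_p$ and discriminant $\Delta$.
A polynomial $f$ of degree at most $2$ with discriminant $\Delta$ satisfies
$|f(s)|_p\geq|\Delta|_p^{1/2}|s-s_0|_p$, where $s_0$ is the root nearest to
$s$. Hence the primitive $(a,b)$ with $p^h\mid G_1(a,b)$ have measure
$O(p^{-h}|\Delta|_p^{-1/2})$. Now \eqref{eq:Gstar} yields
$$
I_p\preceq p^{-5j-4k}p^k\int_\Omega\min\{p^{2j},|G_1|_p^{-1}\}
\ll(j+1)p^{-5j-4k}p^k|\Delta|_p^{-1/2}.
$$
Together with \eqref{eq:first} this completes the proof.
\end{proof}

We record two consequences. By \eqref{eq:euler} and part (iii),
\begin{equation}\label{eq:Sbound}
S(d,q;\m)\ll L_\infty^\kappa(dq)^{-3+\ve}\gcd(q,A)\gcd(d^2,\Delta)^{1/2}.
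\end{equation}
Next, if $d_1$ is square-free and coprime to $\DD d_0q$, then
\begin{equation}\label{eq:Sfactor}
S(d_0d_1,q;\m)=\frac{S(d_0,q;\m)}{d_1^3}
\prod_{p\mid d_1}\Big(\Big(\frac\Delta p\Big)+\frac3p+\lambda(p)\Big).
\end{equation}
Here $\lambda(p)$ depends on $\m$ and $q$, but not on $d_0$ or $d_1$. It
vanishes unless $p\mid An_1n_2n_3$, and it is always
$O(\gcd(p^2,\Delta)^{1/2})$.

\section{Interpretation of the constant}

\begin{lem}\label{l:series}
We have $\sum_{d,q\geq1}S(d,q;\ma0)=\Sing/M$. Both the series and the product
$\Sing$ converge absolutely, and $\Sing\ll L_\infty^\ve$.
\end{lem}

\begin{proof}
When $\m=\ma0$ we have $A=\Delta=0$, and \eqref{eq:Sbound} becomes
\begin{equation}\label{eq:Szero}
S(d,q;\ma0)\ll L_\infty^\kappa(dq)^{-2+\ve}.
\end{equation}
By Lemma \ref{l:local}(i) the series is the product over $p$ of
$\sum_{j,k\geq0}p^{2j+k}I_p$. In the terms with $j+k\leq h$, the pair
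$(a/dq,b/d)$ runs once through $(p^{-h}\Z_p/\Z_p)^2$. By orthogonality these
terms therefore add up to
$$
p^{2h}\meas\big\{(\z,z_4)\in\Z_p^8:\Nm(\z)\in\Lambda_p,\
x_3\equiv0,\ \Nm(z_4)\equiv L_4(\x)\bmod p^h\big\}.
$$
The image of Haar measure on $\Z_p^2$ under $\Nm$ has density $r_p$; see the
formulae at the start of \cite[\S2]{BB}. Let $r_{p,h}(u)$ be the mean of $r_p$
over $u+p^h\Z_p$. After the change of variables \eqref{eq:coord}, the last
expression is
$$
|M|_p\int_{\Z_p^2}r_p(L_1(\x))r_p(L_2(\x))r_{p,h}(L_3(\x))r_{p,h}(L_4(\x))\,\d\x.
$$
Since $r_{p,h}\to r_p$ in $L^4(\Z_p)$, this tends to $|M|_p\sigma_p$ as
$h\to\infty$. This proves the identity.

Lemma \ref{l:local}(iii) now shows that $\sigma_p=1+O(p^{-2})$ for
$p\nmid\DD$. The content of each $L_i$ divides $\DD$, and
$r_p(u)\leq2(1+\nu_p(u))$. Hence H\"older's inequality gives
$\sigma_p\ll(1+\nu_p(\DD))^4$ for every $p$. It follows that
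$\Sing\ll\DD^\ve$.
\end{proof}

\section{Two mean value estimates}

The first estimate is a weighted form of an inequality that goes back to
Elliott \cite{E}.

\begin{lem}\label{l:sieve}
Let $\mcal I$ be an interval of length $H$, let $s\in\N$ and $V\geq1$, and let
$c_t$ be complex numbers supported on odd square-free $t\leq V$. Then
$$
\sum_{\Delta\in\mcal I\cap\Z}\gcd(s^2,\Delta)
\Big|\sum_tc_t\Big(\frac\Delta t\Big)\Big|^2
\ll(sV)^\ve(H+s^2V^2)\sum_t|c_t|^2.
$$
\end{lem}

\begin{proof}
We have $\gcd(s^2,\Delta)\leq\sum_{f\mid s^2,\,f\mid\Delta}f$. For each $f$
write $\Delta=f\Delta'$, absorb $(\frac ft)$ into $c_t$ and open the square.
If $t\neq t'$ then $(\frac{\cdot}{tt'})$ is non-principal, and its sum over
$\Delta'$ is $O(V\log2V)$ by the P\'olya--Vinogradov inequality. The divisor
$f$ therefore contributes $O\big(f(H/f+V^2\log2V)\sum_t|c_t|^2\big)$.
\end{proof}

For the second estimate, let $\mu>0$ and $J\geq1$ satisfy $J\mu\geq1$. For
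$\bj\in\N^3$ define the cell
$$
\mcal Q_\bj:=\{\y\in\R^6:(j_i-1)\mu\leq|y_i|<j_i\mu\text{ for }i=1,2,3\},
$$
where $|y_i|$ is the Euclidean length of $y_i\in\R^2$. Let
$$
\mcal M:=\{\m\in\Z^6:|m_i|\leq J\mu\text{ for }i=1,2,3,\ An_1n_2n_3\neq0\}.
$$
For $f\in\N$, let $N_f(\bj,\Delta)$ be the number of
$\m\in\mcal M\cap\mcal Q_\bj$ such that $f\mid A(\m)$ and $\Delta(\m)=\Delta$.

\begin{lem}\label{l:energy}
We have
$$
\sum_{\bj\in\N^3}\frac1{j_1j_2j_3}\sum_{\Delta\in\Z}N_f(\bj,\Delta)^2
\ll L_\infty^\kappa(J\mu)^\ve J^3\mu^6\Big(1+\frac\mu f\Big)^2.
$$
\end{lem}

\begin{proof}
We suppress factors $L_\infty^\kappa(J\mu)^\ve$. We may then count pairs
$\n,\n'$ instead of pairs $\m,\m'$, and restrict to dyadic ranges
$j_i\sim J_i$. Since $|m_i|\geq1$ we have $J_i\mu\gg1$, and also $J_i\ll J$.
The argument is symmetric in the three indices, so we suppose that $J_3$ is the
least of the $J_i$. Two points in the same cell satisfy
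$$
n_i,n_i'\ll J_i^2\mu^2,\qquad n_i-n_i'\ll J_i\mu^2.
$$

Write $\ell_3=cs+c't$, so that $c\neq0$. Then $G(-c',c)=\beta n_3$ for a
non-zero integer $\beta$ depending only on the $L_i$. The identity
$4AG(s,t)=(2As+Bt)^2-\Delta t^2$ gives
$$
c^2\Delta=E^2-4\beta An_3,\qquad E:=Bc-2Ac'.
$$
The triple $(A,E,n_3)$ determines $G$, and hence $\n$. With the obvious
notation, $\Delta(\n)=\Delta(\n')$ reads
\begin{equation}\label{eq:coinc}
(E-E')(E+E')=4\beta(An_3-A'n_3').
\end{equation}

Suppose that both sides vanish. Then $E'=\pm E$ and $A'n_3'=An_3\neq0$, so that
$\n$ determines $\n'$ up to a divisor function. There are
$O((J_1J_2J_3)^2\mu^6)$ choices of $\n$. After division by $J_1J_2J_3$ they
contribute $O(J^3\mu^6)$.

Otherwise we first choose $A,A',n_3,n_3'$, with $f\mid A$ and $f\mid A'$. The
number of choices is
$$
\ll\Big(1+\frac{J^2\mu^2}f\Big)\Big(1+\frac{J\mu^2}f\Big)J_3^2\mu^2(1+J_3\mu^2).
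$$
Then \eqref{eq:coinc} determines $E,E'$ up to a divisor function. We have
$1+J_3\mu^2\ll J_3\mu(1+\mu)$ and $J_3^3\leq J_1J_2J_3$. The contribution is
therefore
$$
\ll\mu^3(1+\mu)\Big(1+\frac{J^2\mu^2}f\Big)\Big(1+\frac{J\mu^2}f\Big).
$$
If $\mu\leq1$, the last two factors are $O(J^2\mu^2)$ and $O(J\mu)$. If
$\mu>1$, they are $O(J^2\mu(1+\mu/f))$ and $O(J\mu(1+\mu/f))$. The lemma
follows in both cases.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

We may assume that $X$ is large and that $L_\infty\leq X^{1/2}$, since
otherwise the theorem follows from trivial bounds and Lemma \ref{l:series}.
Throughout this section $F_1\lap F_2$ means
$F_1\ll L_\infty^\kappa X^\ve F_2$.

\subsection{The $\delta$-method}

We begin by expanding $r$ in additive characters. The formula is an analogue of
an identity for the divisor function used by Young \cite{Y}.

\begin{lem}\label{l:r}
There are smooth functions $V_d:(0,\infty)\to\R$, for $d\in\N$, such that
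$$
r(n)=\sum_{d\geq1}V_d(n)\sum_{\substack{b\bmod d\\ \gcd(b,d)=1}}
\gamma(b/d)\e(bn/d)\qquad(n\in\N).
$$
We have $V_d(u)=0$ if $d\geq8\sqrt u$. Moreover $V_d(u)=\pi+O(d/\sqrt u)$, and
$u^kV_d^{(k)}(u)\ll_k1$ for $k\geq0$.
\end{lem}

\begin{proof}
Fix a smooth function $V$ on $(0,\infty)$ with $V(y)+V(1/y)=1$, and with
$V(y)=0$ for $y\geq2$. From $r=4(\chi*1)$ we get
$$
r(n)=4\sum_{f\mid n}\big(\chi(f)+\chi(n/f)\big)V(f/\sqrt n).
$$
We insert the identities
$$
1_{f\mid n}=\frac1f\sum_{b\bmod f}\e(bn/f),\qquad
1_{f\mid n}\,\chi(n/f)=\frac1{2if}\sum_{b\bmod4f}\chi(b)\e\Big(\frac{bn}{4f}\Big),
$$
and reduce the fractions to lowest terms. In view of \eqref{eq:gamma} this
gives the stated formula, with $V_d(u)=V^*(d/\sqrt u)$ for odd $d$ and
$V_d(u)=V^*(d/(4\sqrt u))$ for even $d$, where
$$
V^*(y)=4\sum_{l\geq1}\frac{\chi(l)}lV(ly).
$$
Partial summation shows that $V^*(y)=\pi+O(y)$. The derivatives of $V^*$
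involve only terms with $1/2\leq ly\leq2$, which gives the remaining bounds.
\end{proof}

We use the $\delta$-method of Duke, Friedlander and Iwaniec \cite{DFI}, in the
form given by Heath-Brown \cite[Theorem 1, Lemmas 5 and 9]{HB96}. There is a
smooth function $h$ on $(0,\infty)\times\R$ such that, for $Q>1$ and $n\in\Z$,
$$
1_{n=0}=\frac{C_Q}{Q^2}\sum_{q\geq1}\sum_{\substack{a\bmod q\\ \gcd(a,q)=1}}
\e(an/q)\,h\Big(\frac qQ,\frac n{Q^2}\Big),\qquad C_Q=1+O(Q^{-1}).
$$
It vanishes for $x>\max\{1,2|y|\}$. Fix a smooth function $\phi$ supported in
$[-1/2,1/2]$, with $\phi(0)=1$. For $x\leq1$ we have
\begin{equation}\label{eq:h}
\frac{\partial^kh}{\partial y^k}\ll_kx^{-1-k},\qquad
h(x,y)\ll x+\frac x{x^2+y^2},\qquad
\int\phi(y)h(x,y)\,\d y=1+O(x).
\end{equation}
In particular $\int|\phi h|\,\d y\ll1$ and $\int|\phi h|^2\,\d y\ll1/x$.

In the coordinates \eqref{eq:coord} we have
$$
S(w)=\sum_{\substack{\z\in\Z^6\\ \Nm(\z)\in\Lambda}}
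w(\x)\,r(L_4(\x))\,\phi(x_3/Y)\,1_{x_3=0}.
$$
Apply Lemma \ref{l:r} to $r(L_4(\x))$. Only $d\leq12(L_\infty X)^{1/2}$ can
occur, and for these we put $Q=(Y/d)^{1/2}>1$. Detecting first that
$d\mid x_3$ and then that $x_3/d=0$, we obtain
$$
1_{x_3=0}=\frac{C_Q}Y\sum_{q\geq1}\sum_{\substack{a\bmod dq\\ \gcd(a,q)=1}}
\e\Big(\frac{ax_3}{dq}\Big)h\Big(\frac qQ,\frac{x_3}Y\Big).
$$
Define
$$
W_{d,q}(\bu):=\frac{C_Q}Y\,w(\x)V_d(L_4(\x))\,
\phi\Big(\frac{x_3}Y\Big)h\Big(\frac qQ,\frac{x_3}Y\Big),
$$
and let $W_{d,q}=0$ for larger $d$. This function vanishes unless $q\leq Q$.
Poisson summation in $\z$ modulo $Mdq$ yields
\begin{equation}\label{eq:poisson}
S(w)=\sum_{d,q\geq1}\sum_{\m\in\Z^6}S(d,q;\m)F_{d,q}(\m),
\end{equation}
where for $\y\in\R^6$ we put
$$
F_{d,q}(\y):=\int_{\R^6}W_{d,q}(\Nm(\z))\,\e\Big(\frac{-\y\cdot\z}{Mdq}\Big)\d\z.
$$

\subsection{The main term}

On the support of $W_{d,q}$ we have $u_3\geq L_3(\x)/2>0$. Passing to polar
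coordinates, we therefore find that
$$
F_{d,q}(\ma0)=\pi^3MC_Q\int_{\mcal C}w(\x)V_d(L_4(\x))\,\d\x
\int\phi(y)h(q/Q,y)\,\d y.
$$
Since $L_4(\x)\geq Y$, Lemma \ref{l:r} and \eqref{eq:h} give
$$
F_{d,q}(\ma0)=\pi^4M\int_{\mcal C}w
+O\big(M\|w\|_1\min\{1,dqY^{-1/2}\}\big).
$$
This also holds when $q>Q$ or $d>12(L_\infty X)^{1/2}$, since then
$dq>Y^{1/2}$. By Lemma \ref{l:series} and \eqref{eq:Szero}, the terms with
$\m=\ma0$ contribute $\pi^4\Sing\int_{\mcal C}w$, with an error
$$
\lap Y^{-1/2}\|w\|_1\ll(XT)^{1/2}\|w\|_2.
$$
This is acceptable.

\subsection{The non-zero frequencies}

We restrict to dyadic ranges $d\sim D$ and $q\sim R$, where $D\lap X^{1/2}$ and
$R\leq(Y/D)^{1/2}$. Put
$$
K:=\frac{(Y/D)^{1/2}}R\geq1,\qquad\mu:=\frac{DR}{X^{1/2}}.
$$
Then $q/Q\asymp1/K$ and $TK\mu=(DT)^{1/2}$. We note that
\begin{equation}\label{eq:target}
\mu\lap R,\qquad T^2KRD=T^{3/2}(XD)^{1/2}\lap X^{3/4}T^{3/2}.
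\end{equation}

The function $W_{d,q}(\Nm(\z))$ is supported in
$|\z|\ll(L_\infty X)^{1/2}$. Its partial derivatives of order $k$ are
$O_k\big(KY^{-1}(L_\infty^\kappa TKX^{-1/2})^k\big)$. Let
$$
J:=L_\infty^\kappa X^\ve TK,\qquad U:=J^2\mu^2,
$$
with $\kappa$ sufficiently large, so that $DT\leq U\lap DT$. Repeated
integration by parts shows that the $\m$ with $\max_i|m_i|>J\mu$ contribute
$O(1)$ to \eqref{eq:poisson}. The theorem is thus a consequence of the next two
lemmas, in which $\mcal M$ is as in Lemma \ref{l:energy}.

\begin{lem}\label{l:degenerate}
The non-zero $\m$ with $\max_i|m_i|\leq J\mu$ and $An_1n_2n_3=0$ contribute
$\lap X^{3/4}T^{3/2}\|w\|_2$ to the part of \eqref{eq:poisson} with $d\sim D$
and $q\sim R$.
\end{lem}

\begin{proof}
In polar coordinates $F_{d,q}(\m)$ is the integral over $\bu\in\R_{>0}^3$ of
$\pi^3W_{d,q}(\bu)$ against three Bessel functions of order $0$, with arguments
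$2\pi|m_i|u_i^{1/2}/(Mdq)$. This Bessel function is
$O(\min\{1,y^{-1/2}\})$ at $y>0$. Integrating over $x_3$, we deduce that
$$
F_{d,q}(\m)\lap\varpi(\n)\int\frac{X^{3/4}|w(\x)|}{|L_1L_2L_3|^{1/4}}\,\d\x,
\qquad\varpi(\n):=\prod_{n_i\neq0}\Big(\frac{\mu^2}{n_i}\Big)^{1/4}.
$$
Now $|L_1L_2L_3|^{-1/2}\leq\sum_{i<j\leq3}|L_iL_j|^{-3/4}$, and the integral of
this over $[-X,X]^2$ is $\lap X^{1/2}$. By Cauchy's inequality, therefore,
$F_{d,q}(\m)\lap\varpi(\n)X\|w\|_2$.

We apply \eqref{eq:Sbound}. The sum of $\gcd(d^2,\Delta)^{1/2}$ over $d\sim D$
is $\lap D$ if $\Delta\neq0$, and $O(D^2)$ if $\Delta=0$. The sum of
$\gcd(q,A)$ over $q\sim R$ is $\lap R$ if $A\neq0$, and $O(R^2)$ if $A=0$.
Since $X(DR)^{-2}=\mu^{-2}$, the contribution in question is
$\lap\mu^{-2}\Sigma\|w\|_2$, where
$$
\Sigma=\sum_{\substack{\ma0\neq\n\in\Z^3\cap[0,U]^3\\ An_1n_2n_3=0}}
\varpi(\n)\,(1+D1_{\Delta=0})(1+R1_{A=0}).
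$$

If just one $n_i$ is non-zero then $A\Delta\neq0$, and such $\n$ contribute
$O(\mu^{1/2}U^{3/4})$ to $\Sigma$. Suppose that exactly two are non-zero, say
$n_1$ and $n_2$. Then $G=\ell_3(n_1\ell_2+n_2\ell_1)$, so that $A\Delta=0$ only
on two lines through the origin. This case contributes
$O(\mu U^{3/2}+DR\mu U^{1/2})$.

Finally, suppose that $n_1n_2n_3\neq0$ and $A=0$. Any two of the $n_i$ then
determine the third, and
$(n_1n_2n_3)^{-1/4}\leq\sum_{i<j}(n_in_j)^{-3/8}$. If in addition $\Delta=0$,
then $G=Ct^2$ and $\n$ lies on a fixed line through the origin. This case
contributes $O(R\mu^{3/2}U^{5/4}+DR\mu^{3/2}U^{1/4})$.

Recalling that $U^{1/2}=J\mu$ and $D\leq U$, we conclude that
$$
\mu^{-2}\Sigma\ll J^{3/2}+RJU\lap(TK)^{3/2}+T^2KRD.
$$
The lemma follows from \eqref{eq:target} and the bound $K\leq X^{1/2}$.
\end{proof}

\begin{lem}\label{l:generic}
For each $q\sim R$ we have
$$
\sum_{\m\in\mcal M}\Big|\sum_{d\sim D}S(d,q;\m)F_{d,q}(\m)\Big|
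\lap T^2KD\|w\|_2.
$$
\end{lem}

\begin{proof}
Write $d=d_0d_1$, where $d_1$ is the product of the primes $p\nmid\DD q$ that
divide $d$ exactly once. Then $d_0$ is the product of a square-full number and
a divisor of $\DD q$, whence
\begin{equation}\label{eq:d0}
\sum_{d_0\leq2D}d_0^{-1/2}\lap1.
\end{equation}
We extend $\lambda$ multiplicatively and multiply out the product in
\eqref{eq:Sfactor}, writing $d_1=klt$. This gives
$$
\sum_{d\sim D}S(d,q;\m)F_{d,q}(\m)=\sum_{d_0,l,k}(d_0q)^3S(d_0,q;\m)\,
\lambda(k)\Big(\prod_{p\mid l}\frac3p\Big)\Phi_{d_0,l,k}(\Delta(\m),\m),
$$
where for $\Delta\in\Z$ and $\y\in\R^6$ we put
$$
\Phi_{d_0,l,k}(\Delta,\y):=\sum_t\Big(\frac\Delta t\Big)
\frac{F_{d,q}(\y)}{(dq)^3},\qquad d=d_0klt.
$$
The last sum is over $t$ such that $d\sim D$ and such that $klt$ is square-free
and coprime to $\DD d_0q$.

For $\m\in\mcal M$ only $O(X^\ve)$ values of $k$ have $\lambda(k)\neq0$, since
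$k$ must divide $An_1n_2n_3\neq0$. We apply Cauchy's inequality to the sum over
$k$, and then forget this divisibility condition. By \eqref{eq:Sbound}, the sum
in the lemma is
\begin{equation}\label{eq:split}
\lap\sum_{d_0,l}\frac1l\sum_{\bj}\sum_\Delta N(\bj,\Delta)\Psi_{d_0,l}(\bj,\Delta),
\end{equation}
where $N(\bj,\Delta)=\sum_{f\mid q}fN_f(\bj,\Delta)$ and
$$
\Psi_{d_0,l}(\bj,\Delta)^2:=\sum_k\gcd\big((d_0k)^2,\Delta\big)
\sup_{\y\in\mcal Q_\bj}|\Phi_{d_0,l,k}(\Delta,\y)|^2.
$$
Lemma \ref{l:energy}, the triangle inequality and the bound $\mu\lap R$ show
that
\begin{equation}\label{eq:N}
\Big(\sum_{\bj,\Delta}\frac{N(\bj,\Delta)^2}{j_1j_2j_3}\Big)^{1/2}
\lap J^{3/2}\mu^3\sum_{f\mid q}(f+\mu)\lap J^{3/2}\mu^3R.
\end{equation}

As $\m$ runs over $\mcal M\cap\mcal Q_\bj$, each $n_i$ is at most $U$ and
varies by $O(J\mu^2)$. Hence $\Delta(\m)$ stays in an interval $\mcal I_\bj$ of
length $\lap U^2/J\lap D^2T$. We claim that
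\begin{equation}\label{eq:Psi}
\sum_\bj j_1j_2j_3\sum_{\Delta\in\mcal I_\bj}\Psi_{d_0,l}(\bj,\Delta)^2
\lap\frac{D^2T\|w\|_2^2}{d_0l\mu^6KR^2},
\end{equation}
the sum being over the cells that meet $\mcal M$.

The function $\Phi=\Phi_{d_0,l,k}(\Delta,\cdot)$ depends only on
$|y_1|,|y_2|,|y_3|$. The orbit of any point of $\mcal Q_\bj$ under rotations of
the three planes contains $\gg j_1j_2j_3$ points at mutual distances at least
$\mu$. We apply Sobolev's inequality in the balls of radius $\mu/2$ about these
points. This gives
$$
j_1j_2j_3\sup_{\mcal Q_\bj}|\Phi|^2\ll\sum_{|\alpha|\leq4}\mu^{2|\alpha|-6}
\int_{\mcal Q_\bj^*}|\partial^\alpha\Phi(\y)|^2\,\d\y,
$$
where $\alpha$ is a multi-index and $\mcal Q_\bj^*$ is the $\mu$-neighbourhood
of $\mcal Q_\bj$. We now sum over $\Delta\in\mcal I_\bj$ under the integral
sign, using Lemma \ref{l:sieve} with $s=d_0k$ and $V=2D/(d_0kl)$. Here
$H+s^2V^2\lap D^2T$. The sets $\mcal Q_\bj^*$ have bounded overlap, so that the
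left hand side of \eqref{eq:Psi} is
$$
\lap\frac{D^2T}{\mu^6}\sum_{k,t}\sum_{|\alpha|\leq4}
\frac{\mu^{2|\alpha|}}{(dq)^6}\int_{\R^6}|\partial^\alpha F_{d,q}(\y)|^2\,\d\y,
\qquad d=d_0klt\sim D.
$$
On the support of $W_{d,q}(\Nm(\z))$ we have $|\z|/(Mdq)\lap1/\mu$. By
Plancherel's theorem and \eqref{eq:h}, each summand is therefore
$$
\lap\int_{\R^6}W_{d,q}(\Nm(\z))^2\,\d\z\lap\frac KY\|w\|_2^2
=\frac{\|w\|_2^2}{DKR^2}.
$$
There are $\lap D/(d_0l)$ pairs $k,t$, and \eqref{eq:Psi} follows.

Finally we apply Cauchy's inequality to the sum over $\bj,\Delta$ in
\eqref{eq:split}. By \eqref{eq:N}, \eqref{eq:Psi} and \eqref{eq:d0}, the
outcome is
$$
\lap J^{3/2}\mu^3R\cdot\frac{DT^{1/2}\|w\|_2}{\mu^3K^{1/2}R}
\sum_{d_0,l}\frac1{d_0^{1/2}l^{3/2}}\lap T^2KD\|w\|_2.\qedhere
$$
\end{proof}

On summing Lemma \ref{l:generic} over $q\sim R$ and using \eqref{eq:target}, we
obtain a contribution $\lap X^{3/4}T^{3/2}\|w\|_2$. There are $O(\log^2X)$
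choices of $D$ and $R$, so this completes the proof of Theorem \ref{t:main}.

\section{Proof of Theorems \ref{t:sharp} and \ref{t:smooth}}

Let $\mcal S\subseteq[-Z,Z]^2$ be an open convex set on which the $L_i$ are
positive. Suppose that it has diameter at most $\Pi$, where
$1\leq\Pi\leq3Z$ and $Z\geq1$. We shall show that
\begin{equation}\label{eq:convex}
S(1_{\mcal S})=\pi^4\Sing\meas(\mcal S)
+O\big(L_\infty^\kappa\Pi^{3/4}Z^{9/8+\ve}\big).
\end{equation}
Theorem \ref{t:sharp} is the case $\mcal S=X\RR$, with $Z=r_\infty X$ and
$\Pi=3Z$.

We may assume that $Z$ is large. Let $\rho(\x)$ be the distance from $\x$ to
the complement of $\mcal S$. Since the $L_i$ have integer coefficients and are
positive on $\mcal S$, we have $L_i(\x)\geq\rho(\x)$ for $\x\in\mcal S$. Fix a
smooth probability density on the unit disc, compactly supported in it. For
$y>0$, let $w_y$ be the convolution of its dilate to the disc of radius $y$
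with the characteristic function of $\{\rho>2y\}$. Then $w_y=1$ where
$\rho>3y$, and $w_y=0$ where $\rho<y$. The derivatives of $w_y$ of order $k$
are $O_k(y^{-k})$, and $w_y$ vanishes identically if $y\geq Z$.

Take $Y=Z^{9/8}\Pi^{-1/4}$, so that $Y\geq Z^{5/6}$. By convexity, the set
$\{0<\rho\leq3Y\}$ has area $O(\Pi Y)$ and contains $O(\Pi Y)$ lattice points.
Replacing $1_{\mcal S}$ by $w_Y$ on both sides of \eqref{eq:convex} therefore
costs $O((L_\infty Z)^\ve\Pi Y)$. Next, $w_Y$ is the sum of the functions
$w_y-w_{2y}$ over $y=Y,2Y,4Y,\ldots$ with $y<Z$. Each of these is supported in
$\{y\leq\rho\leq6y\}$, and so has $L^2$ norm $O((\Pi y)^{1/2})$. We apply
Theorem \ref{t:main} with $Z$ in place of $X$ and with $T=Z/y$. Apart from a
factor $L_\infty^\kappa Z^\ve$, the total error is
$$
\ll\Pi Y+\sum_yZ^{9/4}y^{-3/2}(\Pi y)^{1/2}
\ll\Pi Y+\frac{\Pi^{1/2}Z^{9/4}}Y\ll\Pi^{3/4}Z^{9/8}.
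$$
This proves \eqref{eq:convex}.

We turn to Theorem \ref{t:smooth}, allowing the implied constants to depend on
$\omega$ and the $L_i$. By a smooth partition of unity, $\omega(\x/X)$ is the
sum of a function supported in $|\x|\ll1$, which contributes $O(1)$, and of
$O(1)$ pieces for each large power of two $Z\ll X$. These pieces are supported
where $|\x|\asymp Z$, and their derivatives of order $k$ are $O_k(Z^{-k})$. By
condition (ii) we can arrange that, on the support of each piece, two of the
forms have constant sign and modulus $\gg Z$. If either of them is negative,
the piece contributes neither to the sum nor to the integral. Otherwise we
relabel them as $L_3,L_4$ and apply Theorem \ref{t:main} with $T\ll1$. The
error is $O(Z^{7/4+\ve})$, and summing over $Z$ completes the proof.

\section{Proof of Theorem \ref{t:lattice}}\label{s:lattice}

Each of the three parity conditions on $\x$ defines the difference of two
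nested sublattices of $\Z^2$ that contain $2\Z^2$. It therefore suffices to
treat the sum of $\prod_ir(L_i(\x)/d_i)$ over $\Gamma\cap X\RR$, where
$\Gamma\subseteq\Gamma_{\ma D}$ has index at most $4D_1D_2D_3D_4$ in $\Z^2$.

In terms of any basis of $\Gamma$, the forms $L_i/d_i$ become integral linear
forms $L_i'(\y)$, and $X\RR$ becomes a convex region $\mcal S$. The
corresponding product $\Sing'$ and the number $\meas(\mcal S)$ are independent
of the basis. If the basis is reduced with respect to $|\x|$, then the $L_i'$
have coefficients $O(\mcal L)$, and $|\y|\ll r_\infty X$ on $\mcal S$. Thus
\eqref{eq:convex} gives the main term $\pi^4\Sing'\meas(\mcal S)$ and the first
of the two error terms. Lemma \ref{l:series} gives $\Sing'\ll\mcal L^\ve$.

For the second error term put $Z=r'X$. This time we choose a basis that is
reduced with respect to the norm $\max_i|L_i'|$. Let its vectors have norms
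$1\leq\lambda_1\leq\lambda_2$. The coefficients of the $L_i'$ are then at most
$\lambda_2$ in modulus, and $y_i\ll Z/\lambda_i$ on $\mcal S$. Let
$\kappa\geq1$ be admissible in \eqref{eq:convex}. If
$\lambda_2\leq Z^{1/(16\kappa)}$, that estimate has error
$O(Z^{31/16+\ve})$. In the opposite case we bound the sum and the main term
separately. The region $\mcal S$ has area $O(Z^2/\lambda_2)$ and contains
$O(Z^2/\lambda_2+Z)$ lattice points, while each summand is $O(Z^\ve)$ and
$\Sing'\ll\lambda_2^\ve$. In both cases the error is $O(Z^{2-3\delta})$, with
$\delta=1/(60\kappa)$.

If $r_\infty X\geq Z^{1-2\delta}$, then
$Z^{2-3\delta}\leq r_\infty r'X^2Z^{-\delta}$, as required. Otherwise we note
that $X\RR$ does not contain the origin, and so contains $O(r_\infty^2X^2)$
lattice points. The sum and the main term are then both
$$
\ll\mcal L^\ve Z^\delta(r_\infty X)^2\leq\mcal L^\ve r_\infty r'X^2Z^{-\delta}.
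$$
This completes the proof of Theorem \ref{t:lattice}.

\end{document}
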